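# Kakeya Sets and Convex Fourier Multipliers in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a set of directions which does not admit Kakeya sets produces only good convex multipliers. More precisely, if the directional maximal operator $M_\Omega$ is bounded on some $L^r$, $r<\infty$, then the characteristic function of every planar convex set with sides in the directions $\Omega$ is a Fourier multiplier on $L^p$ for $4/3\le p\le 4$. The bound does not depend on the lengths or positions of the sides. We also show that every convex $n$-gon is a multiplier on $L^4$ with norm $O(\log n)$.

## §0 Introduction

For a convex set $K\subset\mathbb R^2$, define
$$\widehat{T_Kf}=\chi_K\hat f .$$
If $\Omega$ is a set of directions, we say that $K$ *has sides in* $\Omega$ when $K$ is an intersection of closed half planes whose boundary lines point in directions from $\Omega$. We write $M_\Omega$ for the maximal operator over rectangles with a side pointing in a direction from $\Omega$.

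C. Fefferman [F] used the Besicovitch set to show that $T_K$ is unbounded on $L^p$, $p\ne2$, when $K$ is a disc. Córdoba [C] showed that for the regular $n$-gon the norm grows at most like a power of $\log n$ when $4/3\le p\le4$. Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal [ADHPR] obtained the power $4|\frac12-\frac1p|$ in the open range.

In the positive direction, Córdoba and R. Fefferman [CF] showed that a bound for $M_\Omega$ gives a bound for $T_K$ when $K$ is an infinite polygon whose vertices have first coordinates $2^k$; see also [HS]. The Littlewood-Paley theory of Nagel, Stein and Wainger [NSW] and of Sjögren and Sjölin [SS] treats further lacunary examples, and conic versions appear in [CR]. The bounded operators $M_\Omega$ were characterized by Bateman [B]. A gap in that argument was found in [HRS] and repaired by Kroc, Lee and Pramanik [KLP]. The outcome is that $M_\Omega$ is bounded exactly when $\Omega$ does not admit Kakeya sets.

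It is natural to ask whether this condition on the directions is by itself enough to bound $T_K$. The argument of [CF] cuts $K$ into pieces with one side each and reassembles them with a Littlewood-Paley inequality. That step is a restriction on the *lengths* of the sides. Even when the slopes are $2^{-k}$, the first coordinates of the vertices can be prescribed at will, and the required inequality is then false in general. (See Król [Kr] for exactly which lengths guarantee it.) We show that no restriction on the lengths is needed.

**Theorem 0.1.** *Suppose $M_\Omega$ is bounded on $L^r$ for some $r<\infty$. Then there is a constant $C_\Omega$ such that*
$$\|T_Kf\|_p\le C_\Omega\|f\|_p,\qquad 4/3\le p\le4,$$
*for every convex set $K$ with sides in $\Omega$.*

**Corollary 0.2.** *If in addition $K$ is bounded and contains the origin in its interior, then the partial sums $\sum_{\nu\in RK}\hat f(\nu)e^{2\pi i\nu\cdot x}$ converge to $f$ in $L^p(\mathbb T^2)$ as $R\to\infty$, for $f\in L^p(\mathbb T^2)$ and $4/3\le p\le4$.*

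A related argument extends the estimate of [ADHPR] from the regular polygon to all convex polygons, and includes the endpoints.

**Theorem 0.3.** *If $K$ is any convex polygon with $n$ sides, then*
$$\|T_Kf\|_p\le C(\log n)^{4|\frac12-\frac1p|}\|f\|_p,\qquad 4/3\le p\le4 .$$

Two questions are left open. We do not know whether Theorem 0.1 holds for all $1<p<\infty$. We also do not prove a converse. Fefferman's argument uses rectangles whose translates are essentially disjoint, and this is more than the construction in [B] provides.

To prove Theorem 0.1 we view $|T_Kg|^2$ as a sum over pairs of frequencies. Up to terms of lower order, the only pairs that matter are chords of $\partial K$. By convexity, the position of a chord is nearly determined by its difference vector. A short translation of one of the two factors therefore changes only the phase of each Fourier coefficient of the product. On the other hand, an exact identity shows that averaging over such translations loses half of $\int|T_Kg|^4$. These two facts are compatible only if $T_Kg$ is small.

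## §½ Outline

We write $\alpha\lesssim\beta$ when $\alpha\le c\beta$ for an absolute constant $c$. For a set $E$, let $P_E$ be the multiplier with symbol $\chi_E$. All functions to which we apply multipliers have bounded, compactly supported Fourier transforms. This class is dense in $L^4$ and is preserved by every $P_E$, so all the norms we absorb below are finite.

We use the following theorem of Journé [J], which extends that of Rubio de Francia [R]. If $\{R\}$ are disjoint rectangles with sides parallel to the axes, possibly unbounded, then
$$\Big\|\Big(\sum_R|P_Rf|^2\Big)^{1/2}\Big\|_4\lesssim\|f\|_4 .\tag{J}$$

By duality and interpolation it is enough to take $p=4$. For a set $\Omega$ of slopes, let $A(\Omega)$ be the supremum of $\|T_K\|_{L^4\to L^4}$ over all sets
$$K=\{\xi:\xi_2>\varphi(\xi_1)\},$$
where $\varphi$ is the maximum of finitely many affine functions with slopes in $\Omega$.

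Multiplier norms are invariant under affine maps and submultiplicative under intersections, and a uniform bound passes to pointwise limits. Divide the directions into four arcs, each of which is carried to the slopes $[0,1]$ by a symmetry of the square. Then any $K$ as in Theorem 0.1 is, up to a null set, an intersection of at most eight sets, each a decreasing limit of affine images of sets of the form above. So it suffices to prove that $A(\Omega)<\infty$ when $\Omega\subset[0,1)$ and $M_\Omega$ is bounded. (The slope $1$ costs one more half plane.)

Corollary 0.2 follows by the usual transference to the torus. The dilates of $K$ also have sides in $\Omega$, and we may increase $R$ slightly so that no lattice point lies on the boundary of $RK$.

In §1 we reduce the bound for $A(\Omega)$ to an almost orthogonality principle, which is proved in §§2–4. The last section contains the proof of Theorem 0.3.

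## §1 Splitting Number and Almost Orthogonality

We recall the splitting number of [B], in recursive form. For $\Omega\subset[0,1)$, say that $\operatorname{split}(\Omega)\ge0$ if $\Omega$ is nonempty. Say that $\operatorname{split}(\Omega)\ge N+1$ if there are disjoint half-open dyadic intervals $J,J'$ with
$$\operatorname{split}(\Omega\cap J)\ge N\quad\text{and}\quad\operatorname{split}(\Omega\cap J')\ge N .$$
The result we need from [B] and [KLP] is this: *if $M_\Omega$ is bounded on $L^r$ for some $1<r<\infty$, then $\operatorname{split}(\Omega)<\infty$.* It is Theorem 1.1 of [KLP], together with the equivalence proved there between admissible finite order lacunarity and finite splitting number. Thus Theorem 0.1 is a consequence of the following statement, whose proof does not use those papers.

**Theorem 1.1.** *There is an absolute constant $C$ such that $A(\Omega)\le C^{N+1}$ whenever $\operatorname{split}(\Omega)\le N$.*

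The inductive step is an analogue for multipliers of Alfonseca's almost orthogonality principle for maximal operators [A]. Let $\varphi$ be the maximum of finitely many affine functions with *negative* slopes, and let $K=\{\xi_2>\varphi(\xi_1)\}$. Put $\sigma=-\varphi'$, taken right continuous, so that $\sigma$ is positive and nonincreasing. The intervals
$$I_k=\{x:2^k\le\sigma(x)<2^{k+1}\},\qquad k\in\mathbb Z,$$
partition $\mathbb R$, and only finitely many are nonempty. We write $g_k=P_{I_k\times\mathbb R}\,g$.

**Proposition 1.2.** *With a constant independent of $\varphi$,*
$$\|T_Kg\|_4\lesssim\|g\|_4+\Big(\sum_k\|T_Kg_k\|_4^4\Big)^{1/4}.$$

Note that (J) gives
$$\sum_k\|g_k\|_4^4\le\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_4^4\lesssim\|g\|_4^4 .\tag{1.1}$$

*Proof of Theorem 1.1.* Let $A_N$ be the supremum of $A(\Omega)$ over finite sets $\Omega\subset[0,1)$ with $\operatorname{split}(\Omega)\le N$. A set with splitting number $0$ is a point, so $A_0\lesssim1$.

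Suppose $\Omega$ is finite and $\operatorname{split}(\Omega)=N\ge1$. No two dyadic intervals $J$ with $\operatorname{split}(\Omega\cap J)=N$ are disjoint, so those contained in $[0,1)$ form a finite chain. Choose $\theta$ in the smallest one. Then $\operatorname{split}(\Omega\cap J)\le N-1$ for every dyadic interval $J$ not containing $\theta$.

We use the following observation twice. If $J$ is an interval of slopes, then $\{x:\varphi'(x)\in J\}$ is an interval. In the vertical strip over it, $K$ agrees with the set defined by only those pieces of $\varphi$ whose slopes lie in $J$. Projections onto strips are uniformly bounded on $L^4$.

By this observation we may treat separately the slopes less than, equal to, and greater than $\theta$. The middle case is a half plane. A shear, followed in the last case by a reflection, puts each of the other cases in the setting of Proposition 1.2. The interval $I_k$ then corresponds to the slopes $\omega$ on one side of $\theta$ with $2^k\le|\omega-\theta|<2^{k+1}$. These slopes are covered by three dyadic intervals of length $2^{k-1}$, none of which contains $\theta$. Using the observation again,
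$$\|T_Kg_k\|_4\lesssim A_{N-1}\|g_k\|_4 .$$
Proposition 1.2 and (1.1) now give $A_N\lesssim1+A_{N-1}$. ∎

## §2 Pairs of Frequencies

Let $a(\xi,\eta)$ be a bounded, compactly supported function on $\mathbb R^2\times\mathbb R^2$. We always write $\zeta=\xi-\eta$, and we define
$$F_a(\zeta,t)=\int a(\xi,\xi-\zeta)\,e^{2\pi it\xi_1}\,d\xi .$$
The basic example is
$$(f\otimes q)(\xi,\eta)=\hat f(\xi)\overline{\hat q(\eta)} .$$
In this case $F_a(\cdot,t)$ is the Fourier transform of $f(\cdot+te_1)\,\bar q$.

For $s>0$ let $\mu_s$ be the probability measure $(\pi/s)e^{-2\pi|t|/s}\,dt$, and let $\mu_0$ be the point mass at $0$. Set
$$\langle a,b\rangle_{(s)}=\iint F_a(\zeta,t/\zeta_1)\,\overline{F_b(\zeta,t/\zeta_1)}\,d\mu_s(t)\,d\zeta .$$
Let $\|a\|_{(s)}$ be the associated seminorm, and let $\|a\|_*=\sup_{s\ge0}\|a\|_{(s)}$.

By Plancherel, $\|f\otimes q\|_{(0)}=\|f\bar q\|_2$. Multiplying $a$ by the characteristic function of a set of $\zeta$'s does not increase any of these seminorms. If each $\zeta$ occurs in the support of at most $L$ of the functions $a_k$, then
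$$\Big\|\sum_ka_k\Big\|_{(s)}^2\le L\sum_k\|a_k\|_{(s)}^2 .\tag{2.1}$$

The next lemma compares the two ways of pairing the vertices of a parallelogram. It is in the spirit of the telescoping identities of Kovač [Ko] and Durcik [D].

**Lemma 2.1.** *For $s>0$,*
$$\langle f_1\otimes f_2,f_3\otimes f_4\rangle_{(s)}+\langle f_1\otimes f_3,f_2\otimes f_4\rangle_{(1/s)}=\int f_1\bar f_2\bar f_3f_4 .$$

*Proof.* We have $\int e^{2\pi itr}d\mu_s(t)=(1+s^2r^2)^{-1}$. Hence both terms on the left are integrals of
$$\hat f_1(\xi)\,\overline{\hat f_2(\xi-\zeta)}\,\overline{\hat f_3(\xi-\zeta')}\,\hat f_4(\xi-\zeta-\zeta')$$
with respect to $d\xi\,d\zeta\,d\zeta'$, against the respective weights
$$\frac{\zeta_1^2}{\zeta_1^2+s^2\zeta_1'^2}\quad\text{and}\quad\frac{s^2\zeta_1'^2}{\zeta_1^2+s^2\zeta_1'^2}.$$
The weights add up to $1$. ∎

**Lemma 2.2.**

A: $\|f\otimes f\|_{(1)}^2=\frac12\|f\|_4^4$ *and* $\|f\otimes f\|_*\le\|f\|_4^2$.

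B: *For every finite sequence $(f_k)$ and every $s\ge0$,*
$$\sum_k\|f_k\otimes q\|_{(s)}^2\le2\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_4^2\|q\|_4^2 .$$

*Proof.* Part A is Lemma 2.1 with four equal functions. Part B is Hölder's inequality when $s=0$. For $s>0$, Lemma 2.1 gives
$$\|f\otimes q\|_{(s)}^2+\langle f\otimes f,q\otimes q\rangle_{(1/s)}=\int|f|^2|q|^2 .\tag{2.2}$$
Apply this to $(f_j,f_k)$, sum in $j$ and $k$, and drop the first terms, which are nonnegative. We get
$$\Big\|\sum_kf_k\otimes f_k\Big\|_{(1/s)}\le\Big\|\sum_k|f_k|^2\Big\|_2 .$$
Now apply (2.2) to $(f_k,q)$, sum in $k$, and use Cauchy-Schwarz and part A. ∎

So for $a=f\otimes f$, passing from $s=0$ to $s=1$ loses a factor $\sqrt2$. The next lemma says that almost nothing is lost when $\zeta$ determines the position of the pair.

**Lemma 2.3.** *Let $0<\delta\le1$. Suppose that for each $\zeta$ the function $b(\xi,\xi-\zeta)$ vanishes unless $\xi_1$ lies in an interval, depending on $\zeta$, of length $\delta|\zeta_1|$. Then*
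$$\|b\|_{(0)}\le\|b\|_{(1)}+C_0\,\delta\,\|b\|_* ,$$
*where $C_0$ is an absolute constant.*

*Proof.* Fix $\zeta$ with $\zeta_1\neq0$ and a point $x_0$ of the interval. The function
$$G(t)=e^{-2\pi itx_0/\zeta_1}F_b(\zeta,t/\zeta_1)$$
is bounded and has spectrum in $[-\delta,\delta]$. Therefore $G'$ is the convolution of $G$ with $\delta^2\kappa(\delta\,\cdot)$ for a fixed Schwartz function $\kappa$. By Cauchy-Schwarz,
$$|G'(t)|^2\lesssim\delta^2(1+|t|)^2B(\zeta),\qquad B(\zeta)=\int|G(r)|^2\frac{\delta\,dr}{(1+\delta|r|)^2}.$$
Since $\mu_1$ has finite moments,
$$|G(0)|\le\|G\|_{L^2(\mu_1)}+\|G-G(0)\|_{L^2(\mu_1)}\le\|G\|_{L^2(\mu_1)}+C\delta B(\zeta)^{1/2}.$$
Finally, $(1+|r|)^{-2}\lesssim\int_0^1\pi\lambda e^{-2\pi\lambda|r|}\,d\lambda$, so
$$\int B(\zeta)\,d\zeta\lesssim\int_0^1\|b\|_{(1/\delta\lambda)}^2\,d\lambda\le\|b\|_*^2 .$$
Take $L^2$ norms in $\zeta$. ∎

## §3 Geometric Construction

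In this section and the next, $\varphi$, $K$, $\sigma$ and $I_k$ are as in Proposition 1.2. The function $\varphi$ is a decreasing bijection of $\mathbb R$; let $\psi$ be its inverse. Then $\xi\in K$ exactly when $\xi_1>\psi(\xi_2)$. Fix an integer $m\ge4$ and put $\varepsilon=2^{1-m}$. We will choose $m$ to be an absolute constant.

Let $E_j$ be the set of $\xi$ such that $\xi_1$ and $\psi(\xi_2)$ lie in equal or adjacent dyadic intervals of length $2^j$. Then $E_j\subset E_{j+1}$, and
$$\{|\xi_1-\psi(\xi_2)|<2^j\}\subset E_j\subset\{|\xi_1-\psi(\xi_2)|<2^{j+1}\}.$$

The difference $E_{j+1}\setminus E_j$ is the disjoint union of the rectangles $I\times\varphi(I')$, where $I,I'$ are dyadic intervals of length $2^j$ that are neither equal nor adjacent, but whose parents are equal or adjacent. We call these *Whitney rectangles*. For each $I$ there are at most three choices of $I'$. The Whitney rectangles of all generations are disjoint, and each lies in $K$ or in its complement.

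For a finite sequence $f=(f_k)$, or a single function, we write
$$|f|=\Big(\sum_k|f_k|^2\Big)^{1/2},\qquad Sf=\Big(\sum_k\sum_R|P_Rf_k|^2\Big)^{1/2},$$
where $R$ runs over the Whitney rectangles.

Let $Q_+=\{\zeta_1>0,\ \zeta_2>0\}$ and $Q_-=\{\zeta_1>0,\ \zeta_2<0\}$. We say that $(\xi,\eta)$ is a *crossing pair* if $\xi\in K$, $\eta\notin K$ and $\zeta\in Q_-$. For such a pair write
$$\zeta=(w,-h),\qquad\alpha=\psi(\eta_2),\qquad\beta=\psi(\xi_2).$$
Then
$$\eta_1\le\alpha<\beta<\xi_1,\qquad\int_\alpha^\beta\sigma=h .$$
In particular, if $2^j\le w<2^{j+1}$, then $\xi$ and $\eta$ both lie in $E_{j+1}$. We call the pair *shallow* if both points lie in $E_{j-m}$, and *deep* otherwise. Let $\chi_{\rm deep}$ and $\chi_{\rm shallow}$ be the characteristic functions of these two sets of pairs.

**Lemma 3.1.** *Suppose each $f_k$ has spectrum in $K$ and each $q_k$ has spectrum in the complement of $K$. Then*
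$$\Big\|\chi_{\rm deep}\sum_kf_k\otimes q_k\Big\|_*\le C_m\Big(\|Sf\|_4\|\,|q|\,\|_4+\|\,|f|\,\|_4\|Sq\|_4+\|Sf\|_4\|Sq\|_4\Big).$$

*Proof.* Constants in this proof may depend on $m$. Let $D_j=E_{j+1}\setminus E_{j-m}$, and let $S_j$ be the part of $S$ coming from the rectangles in $D_j$. Then $\sum_j(S_jf)^2\le(m+1)(Sf)^2$. For a crossing pair with $2^j\le w<2^{j+1}$,
$$\chi_{\rm deep}(\xi,\eta)=\chi_{D_j}(\xi)+\chi_{D_j}(\eta)-\chi_{D_j}(\xi)\chi_{D_j}(\eta).$$
Let $a_1,a_2,a_3$ be the three resulting parts of the sum.

For $R=I\times\varphi(I')\subset D_j$, let $c_R$ be the left endpoint of the dyadic interval of length $2^j$ containing $I$. Each point of $2^j\mathbb Z$ arises from at most $C_m$ rectangles. Let $V_R$ be the multiplier with symbol $\vartheta(2^{-j}(\eta_1-c_R))$, where $\vartheta\in C_c^\infty(\mathbb R)$ equals $1$ on $[-4,4]$. Bessel's inequality, applied on consecutive intervals of length $2^{-j}$, gives
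$$\sum_k\sum_{R\subset D_j}|V_Rq_k(x)|^2\lesssim\int|q|^2(x-ye_1)\frac{2^j\,dy}{(1+2^j|y|)^2}\lesssim M_1(|q|^2)(x).$$
Here $M_1$ is the Hardy-Littlewood maximal operator in the first variable.

For $\zeta\in Q_-$ with $2^j\le\zeta_1<2^{j+1}$, the function $F_{a_1}(\zeta,t)$ is the Fourier transform at $\zeta$ of
$$\sum_k\sum_{R\subset D_j}P_Rf_k(x+te_1)\,\overline{V_Rq_k(x)} .$$
The square of the modulus of this sum is $\lesssim S_jf(x+te_1)^2M_1(|q|^2)(x)$.

For these $\zeta$, the distribution of $t/\zeta_1$ under $\mu_s$ is at most $2\mu_{s2^{-j}}$. So by Plancherel,
$$\begin{aligned}\|a_1\|_{(s)}^2&\lesssim\sum_j\iint S_jf(x+te_1)^2\,M_1(|q|^2)(x)\,dx\,d\mu_{s2^{-j}}(t)\\&\lesssim\int(Sf)^2\,M_1M_1(|q|^2)\lesssim\|Sf\|_4^2\,\|\,|q|\,\|_4^2 ,\end{aligned}$$
uniformly in $s$. The term $a_2$ is treated in the same way, with $f$ and $q$ exchanged.

In $a_3$ only pairs of rectangles $R,R'\subset D_j$ with $|c_R-c_{R'}|\le2^{j+2}$ contribute. The corresponding sum is therefore $\lesssim S_jf(x+te_1)\,Sq(x)$, and the same computation applies with $(Sq)^2$ in place of $M_1(|q|^2)$. ∎

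We turn to shallow pairs. For these,
$$\alpha-\eta_1\le\varepsilon w,\qquad\xi_1-\beta\le\varepsilon w,\qquad(1-2\varepsilon)w\le\beta-\alpha\le w .\tag{3.1}$$
Since $\sigma$ is nonincreasing,
$$\sigma(x)\le\frac h{\beta-\alpha}\le\frac{2h}w\quad\text{for }x\ge\beta .\tag{3.2}$$

Define the sectors
$$\Sigma_k=\{(w,-h)\in Q_-:2^{k-1}\le h/w\le2^{k+m}\}.$$
A shallow pair with $\xi_1\in I_k$ is called *parallel* if $\zeta\in\Sigma_k$, and *transversal* otherwise. By (3.2) such a pair always has $h/w\ge2^{k-1}$. Hence a transversal pair has $h/w>2^{k+m}$, and so
$$\sigma(x)\le\varepsilon h/w\quad\text{for }x\ge\xi_1 .\tag{3.3}$$

**Lemma 3.2.** *If $(\xi,\eta)$ and $(\xi',\eta')$ are transversal pairs with the same difference $\zeta=(w,-h)$, then $|\xi_1-\xi_1'|\le5\varepsilon w$.*

*Proof.* We may assume $\alpha\le\alpha'$. Since $\int_\alpha^\beta\sigma=h=\int_{\alpha'}^{\beta'}\sigma$, we have $\beta\le\beta'$ and
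$$\int_\alpha^{\alpha'}\sigma=\int_\beta^{\beta'}\sigma .$$
By (3.1), (3.2) and (3.3), every interval $J\subset[\beta,\infty)$ satisfies
$$\int_J\sigma\le\varepsilon h\,(2+|J|/w).\tag{3.4}$$
If $\alpha'\ge\beta$, then (3.4) with $J=[\alpha',\beta']$ gives $h\le3\varepsilon h$, which is false. So $\alpha'<\beta$.

Put $\ell=\alpha'-\alpha\le w$. The average of $\sigma$ over $[\alpha,\alpha']$ is at least its average over $[\alpha,\beta]$, which is at least $h/w$. Also $\beta'-\beta\le\ell+2\varepsilon w\le2w$. Therefore
$$\frac{\ell h}w\le\int_\alpha^{\alpha'}\sigma=\int_\beta^{\beta'}\sigma\le4\varepsilon h .$$
Finally, $|\xi_1-\xi_1'|=|\eta_1-\eta_1'|\le\ell+\varepsilon w\le5\varepsilon w$. ∎

## §4 Proof of the Almost Orthogonality Principle

We now fix $m\ge4$ so that $5C_0\varepsilon\le1/10$, with $C_0$ as in Lemma 2.3. Let
$$u=T_Kg,\qquad v=g-u,$$
and let $u_k,v_k$ be their projections to the strips $I_k\times\mathbb R$. Thus $u_k=T_Kg_k$. Write
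$$\gamma=\|g\|_4,\qquad U=\|u\|_4,\qquad\Gamma=\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_4,\qquad\Lambda=\Big(\sum_k\|u_k\|_4^4\Big)^{1/4}.$$
Proposition 1.2 follows at once from the next statement.

**Claim 4.1.**

A: $U\lesssim\gamma+\Gamma$.

B: $\Gamma\lesssim\gamma+\Lambda$.

We first make three remarks.

1. For a Whitney rectangle $R$, each of $P_Ru$ and $P_Rv$ is either $P_Rg$ or $0$. So (J) gives $\|Su\|_4+\|Sv\|_4\lesssim\gamma$. The same bound holds for the sequences $(u_k)$ and $(v_k)$, because the sets $R\cap(I_k\times\mathbb R)$ are again disjoint rectangles.

2. Since $K+Q_+\subset K$, the products $v\bar u$ and $v_k\bar u_k$ have no spectrum in $Q_+$. As in Cotlar's identity for the Hilbert transform, this gives
$$P_{Q_+}|u|^2=P_{Q_+}(g\bar u),\qquad P_{Q_+}|u_k|^2=P_{Q_+}(g_k\bar u_k).\tag{4.1}$$

3. Every real function $W\in L^2$ satisfies
$$\|W\|_2^2=2\|P_{Q_+}W\|_2^2+2\|P_{Q_-}W\|_2^2 .\tag{4.2}$$

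*Proof of Claim 4.1 A.* Let $a=\chi_{Q_-}(\zeta)\,(u\otimes u)$. By (4.1) and (4.2),
$$\|a\|_{(0)}^2\ge\tfrac12U^4-\gamma^2U^2,\qquad\text{so}\qquad\|a\|_{(0)}\ge2^{-1/2}U^2-\gamma U .\tag{4.3}$$
A change of variables shows that $|F_{u\otimes u}(-\zeta,-t)|=|F_{u\otimes u}(\zeta,t)|$. Hence $Q_-$ and $-Q_-$ contribute equally to $\|u\otimes u\|_{(1)}^2$, and Lemma 2.2 A gives
$$\|a\|_{(1)}\le\tfrac12U^2,\qquad\|a\|_*\le U^2 .\tag{4.4}$$

Now $u\otimes u=u\otimes g-u\otimes v$, and the function $\chi_{Q_-}(u\otimes v)$ is supported on crossing pairs. Let $b$ be its restriction to the transversal pairs. Then $a=e-b$, where
$$e=\chi_{Q_-}(u\otimes g)-\chi_{\rm deep}(u\otimes v)-\sum_k\chi_{\Sigma_k}(\zeta)(1-\chi_{\rm deep})(u_k\otimes v).$$
The last sum is the contribution of the parallel pairs. We claim that
$$\|e\|_*\lesssim(\gamma+\Gamma)(U+\gamma).\tag{4.5}$$

The first term of $e$ is $\lesssim U\gamma$ by Lemma 2.2 B. The second is $\lesssim\gamma(U+\gamma)$ by Lemma 3.1 and the first remark.

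The sectors $\Sigma_k$ have bounded overlap. So by (2.1), the square of the $(s)$ seminorm of the third term is
$$\lesssim\sum_k\|u_k\otimes v\|_{(s)}^2+\sum_k\|\chi_{\rm deep}(u_k\otimes v)\|_{(s)}^2 .$$
The first sum is at most $2\Gamma^2(U+\gamma)^2$ by Lemma 2.2 B.

The second sum equals $\mathbb E\,\|\chi_{\rm deep}(f\otimes v)\|_{(s)}^2$, where $f=\sum_k\pm u_k$ with independent random signs. By Khinchin's inequality, (J) and (1.1),
$$\mathbb E\|f\|_4^2\lesssim\Gamma^2,\qquad\mathbb E\|Sf\|_4^2\lesssim\mathbb E\Big\|\sum_k\pm g_k\Big\|_4^2\lesssim\gamma^2 .$$
Lemma 3.1 therefore bounds the second sum by a constant times $\gamma^2(U+\gamma)^2+\Gamma^2\gamma^2$. This proves (4.5).

By Lemma 3.2 we may apply Lemma 2.3 to $b$ with $\delta=5\varepsilon$. Since $b=e-a$, we obtain
$$\|a\|_{(0)}\le\|a\|_{(1)}+\tfrac1{10}\|a\|_*+3\|e\|_* .$$
Inserting (4.3), (4.4) and (4.5),
$$\Big(\frac1{\sqrt2}-\frac12-\frac1{10}\Big)U^2\lesssim(\gamma+\Gamma)(U+\gamma).$$
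The constant on the left is positive, so $U\lesssim\gamma+\Gamma$. ∎

*Proof of Claim 4.1 B.* Apply (4.2) to $W=\sum_k|u_k|^2$, for which $\|W\|_2=\Gamma^2$. By (4.1) and (1.1), $\|P_{Q_+}W\|_2\lesssim\gamma\Gamma$. On $Q_-$ we write $|u_k|^2=u_k\bar g_k-u_k\bar v_k$. This gives
$$\Gamma^2\lesssim\gamma\Gamma+\Big\|\chi_{\rm deep}\sum_ku_k\otimes v_k\Big\|_{(0)}+\Big\|\sum_k\chi_{\rm shallow}(u_k\otimes v_k)\Big\|_{(0)} .$$
The deep term is $\lesssim\gamma(\Gamma+\gamma)$ by Lemma 3.1 and the first remark.

Consider a shallow pair with $\xi_1,\eta_1\in I_k$. Then $[\alpha,\beta]\subset I_k$, so $2^k\le h/(\beta-\alpha)\le2^{k+1}$. By (3.1), $2^{k-1}\le h/w\le2^{k+1}$. Thus each $\zeta$ occurs for at most three values of $k$. By (2.1), and by Lemma 3.1 applied to each $k$ separately,
$$\begin{aligned}\Big\|\sum_k\chi_{\rm shallow}(u_k\otimes v_k)\Big\|_{(0)}^2&\lesssim\sum_k\Big(\|u_k\bar v_k\|_2^2+\|\chi_{\rm deep}(u_k\otimes v_k)\|_{(0)}^2\Big)\\&\lesssim\sum_k\big(\|u_k\|_4^4+\|g_k\|_4^4\big)\lesssim\Lambda^4+\gamma^4 .\end{aligned}$$
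Altogether $\Gamma^2\lesssim\gamma\Gamma+\gamma^2+\Lambda^2$, which is the claim. ∎

This completes the proofs of Proposition 1.2, Theorem 1.1 and Theorem 0.1.

## §5 The Finite Case

It remains to prove Theorem 0.3, and again it suffices to take $p=4$. Rotate the polygon so that no side is vertical. Within the vertical strip over the polygon, its characteristic function is $\chi_{K^+}+\chi_{K^-}-1$. Here $K^+$ is the region above the lower sides and $K^-$ is the region below the upper sides. So it is enough to prove the following.

**Proposition 5.1.** *Let $K=\{\xi_2>\varphi(\xi_1)\}$, where $\varphi$ is the maximum of at most $n$ affine functions and $n\ge2$. Then $\|T_Kg\|_4\lesssim(\log n)\|g\|_4$.*

*Proof.* Number the intervals on which $\varphi$ is affine from left to right. Let $f^j$ denote the projection of $f$ to the $j$th vertical strip. Let $u=T_Kg$ and $v=g-u$, and put
$$\gamma=\|g\|_4,\qquad U=\|u\|_4,\qquad\Gamma=\Big\|\Big(\sum_j|u^j|^2\Big)^{1/2}\Big\|_4 .$$
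Let $P$ be the projection onto $\{\zeta_1>0\}$.

First, for any four functions,
$$\Big|\sum_{j>k}\big\langle P(f_1^j\bar f_2),P(f_3^k\bar f_4)\big\rangle\Big|\lesssim(\log n)\prod_{i=1}^4\|f_i\|_4 .\tag{5.1}$$
This follows from the Rademacher-Menshov decomposition. Group the pairs $j>k$ according to the smallest dyadic interval of indices containing both. For each of the $O(\log n)$ possible lengths we obtain a sum of terms $\langle P(f_1^{J_+}\bar f_2),P(f_3^{J_-}\bar f_4)\rangle$. Here $J_+$ and $J_-$ are the two halves of disjoint intervals of indices, and $f^J=\sum_{j\in J}f^j$. Cauchy-Schwarz, Hölder's inequality and (J) bound this sum by a constant times $\prod\|f_i\|_4$.

Second, convexity gives
$$\big\langle P(u^j\bar v),P(v^k\bar u)\big\rangle=0\quad\text{for }j>k .\tag{5.2}$$
To see this, fix $\zeta$ with $\zeta_1>0$. The function $d(x)=\varphi(x)-\varphi(x-\zeta_1)$ is nondecreasing. If $\xi\in K$ and $\xi-\zeta\notin K$, then $d(\xi_1)<\zeta_2$. If $\xi'\notin K$ and $\xi'-\zeta\in K$, then $d(\xi_1')>\zeta_2$. Hence $\xi_1<\xi_1'$. So for $j>k$ the two functions in (5.2) have disjoint spectra.

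Let $Z_j=P(u^j\bar u)$. Then
$$P(u^j\bar v)=P(u^j\bar g)-Z_j,\qquad P(v^k\bar u)=P(g^k\bar u)-Z_k .$$
By (5.2), for $j>k$ the product $\langle Z_j,Z_k\rangle$ is a signed sum of three inner products, each containing a factor $g$. Summing with (5.1),
$$\tfrac12U^4=\Big\|\sum_jZ_j\Big\|_2^2\lesssim\Gamma^2U^2+(\log n)(U^3\gamma+U^2\gamma^2).$$
Therefore $U\lesssim\Gamma+\gamma\log n$.

We estimate $\Gamma$ by the standard weighted argument. Each $u^j$ is the projection of $g^j$ onto a half plane. Let $M$ be the maximal operator along the normals to these half planes. By Katz's theorem [Ka], its $L^2$ norm is at most $B=C\log n$. Given $0\le\rho\in L^2$, put
$$W=\sum_{i\ge0}(2B)^{-i}M^i\rho .$$
Then $W\ge\rho$, $\|W\|_2\le2\|\rho\|_2$ and $MW\le2BW$. So $W$ is an $A_1$ weight with constant $\lesssim B$ on almost every line in each normal direction.

By Petermichl's theorem [P], the norm of the Hilbert transform on a weighted $L^2$ space is at most a constant times the $A_2$ constant of the weight. Applying this on each line, and then using (J),
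$$\int\sum_j|u^j|^2\rho\lesssim B^2\int\sum_j|g^j|^2W\lesssim B^2\gamma^2\|\rho\|_2 .$$
Hence $\Gamma\lesssim\gamma\log n$, and the proposition follows. ∎
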